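# On Fano fibrations of large length

Claude

*Autonomous unpublished manuscript*

## Introduction.

Many of the manifolds met in adjunction theory and in Mori theory come with a contraction $\varphi:X\to Y$ whose general fibre is a Fano manifold. The contraction theorem says little about the other fibres: their dimension may jump, and $Y$ may be singular. In this paper we bound the locus where this happens. Let $n=\dim X$ and let $\ell$ be the least anticanonical degree of a rational curve contracted by $\varphi$. *If $\ell>n/2$, then $Y$ is smooth and $\varphi$ is flat with irreducible fibres. For arbitrary $\ell$ the same holds outside a subset of $Y$ of dimension at most $n-2\ell$* (Theorems 6.1 and 6.2). For all $n\ge 2\ell\ge4$ this bound is attained by projectivizations of the Bănică sheaves of Ballico and Wiśniewski [BW].

The question goes back to scrolls. Beltrametti and Sommese conjectured that a scroll over a base of dimension $m$ is a projective bundle if $n\ge 2m-1$ [BS2, 14.1.10]. This was proved in [BW, 2.6] for projectivizations of sheaves, and in [W2] for a very ample polarization and $n\ge 2m$. For bases of small dimension see [BSW] and [T], and for fibres whose dimension jumps by at most one see [AW1]. Höring and Novelli extended the conjecture to elementary contractions of maximal length [HN]. Quadric fibrations with a very ample polarization were studied in [BS1]. These works rely on knowing the general fibre. Our theorem needs no such knowledge and no polarization. It contains both conjectures, and it applies equally to quadric, del Pezzo and Mukai fibrations and to fibrations of any higher coindex.

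The starting point is Wiśniewski's argument with two families of rational curves through a point, which shows that a Fano manifold of large index has Picard number one [W1]. We carry it over to cohomology classes of higher degree on a singular fibre. The dimension count is replaced by the relative hard Lefschetz theorem, in the spirit of Hartshorne's proof of Barth's theorem [H] and of the work of de Cataldo and Migliorini [dCM].

Sections 1 and 2 collect what we need about weights and about rational curves, and Section 3 gives examples. In Section 4, the core of the paper, we show that the dimension of the fibres does not jump. In Section 5 we deduce the smoothness of the base by reduction modulo $p$. The last section contains the theorems and their consequences for adjunction.

**Notation and assumptions.** Except in Section 5 we work over the complex numbers. Cohomology has rational coefficients. Line bundles are written additively and identified with their first Chern classes. For a scheme $V$ over $Y$ and a point $y\in Y$, the fibre is denoted by $V_y$.

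## 1. Weights and perversity.

*(1.0).* By a *complex* we mean an object of the bounded derived category of mixed Hodge modules. We write $A\langle k\rangle$ for $A(k)[2k]$. If $W$ is a disjoint union of irreducible varieties, then $I_W$ denotes its intersection complex, normalized to be $\mathbf Q$ in degree $0$ on the smooth locus. It is pure of weight $0$, its cohomology sheaves lie in non-negative degrees, and the natural map $\mathbf Q_W\to I_W$ is injective on stalks.

We use the following facts; see [S1, 5.3.1], [S2, 4.5, 4.6] and [BBD, 4.2.4].

(a) Inverse images and proper direct images preserve complexes of weights $\le0$. A complex $A$ has weights $\le 0$ if and only if each stalk $H^j(A_z)$ has weights $\le j$. If $A$ has weights $\le 0$ and $B$ is pure of weight $0$, then $\mathrm{Hom}(A,B[1])=0$. Both the ordinary and the perverse truncations are defined on complexes.

(b) Let $f:W\to Z$ be projective, with $W$ irreducible of dimension $w$, and let $\eta$ be $f$-ample. Then $Rf_*I_W$ is pure of weight $0$ and isomorphic to $\bigoplus Q^j[-j]$, where the perverse cohomology objects $Q^j$ are semisimple. Moreover $\eta^k:Q^{w-k}\to Q^{w+k}(k)$ is an isomorphism for every $k\ge 0$.

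(c) If the fibres of a proper map $g$ have dimension $\le s$, then $Rg_*$ maps ${}^pD^{\ge j}$ to ${}^pD^{\ge j-s}$.

For $Z$ projective and $A$ of weights $\le 0$, we denote by $\bar H^i(Z,A)$ the weight $i$ quotient of $H^i(Z,A)$. The next two lemmas are standard weight arguments, compare [D, 8.2] and [We].

**Lemma 1.1.** *Let $A\to B$ be a morphism of complexes of weights $\le0$ on a projective scheme $Z$. Assume that $\bar H^j(A_z)\to\bar H^j(B_z)$ is injective for all $z\in Z$ and all $j\le i$. Then $\bar H^i(Z,A)\to\bar H^i(Z,B)$ is injective. In particular, a surjection $Z'\to Z$ of projective schemes induces injections $\bar H^i(Z)\to\bar H^i(Z')$.*

**Proof.** Let $C$ be the cone. By the long exact sequence, $H^j(C_z)$ has weights $\le j$ for $j<i$. So the ordinary truncation $\tau_{<i}C$ has weights $\le 0$, and $H^{i-1}(Z,C)=H^{i-1}(Z,\tau_{<i}C)$ has weights $<i$. The kernel of $H^i(Z,A)\to H^i(Z,B)$ is a quotient of this group, which proves the first assertion. For the second, take $A=\mathbf Q_Z$ and let $B$ be the direct image of $\mathbf Q_{Z'}$. ∎

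**Lemma 1.2.** *Let $B$ be a complex of weights $\le 0$ on a projective scheme $Z$, and let $\mathbf Q_Z\to B$ be injective on stalks. Let $v:V\to Z$ be a morphism with $V$ smooth and projective. Then $v^*$ factors as $\bar H^*(Z)\to\bar H^*(Z,B)\to H^*(V)$, and the second map is $H^*(Z)$-linear.*

**Proof.** The cone $C$ of $\mathbf Q_Z\to B$ has weights $\le 0$, so $\mathrm{Hom}(C,Rv_*\mathbf Q_V[1])=0$. Hence $\mathbf Q_Z\to Rv_*\mathbf Q_V$ extends to $B$. ∎

Let now $g:V\to Y$ be projective and let $A$ be a complex on $V$. Then $H^i(V_y,A)$ is the stalk of $R^ig_*A$ at $y$.

**Definition 1.3.** A class in $H^i(V_y,A)$ has *perversity $\le c$* if it comes from the stalk of ${}^p\tau_{\le c}Rg_*A$. It is *vertical* if the corresponding germ of a section of $R^ig_*A$ vanishes on a dense open subset of a neighbourhood of $y$.

A morphism $Rg_*A\to Rg'_*A'\langle-k\rangle$ of complexes on $Y$ takes vertical classes to vertical classes. It takes classes of perversity $\le c$ to classes of perversity $\le c-2k$.

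**Lemma 1.4.** *Let $W\xrightarrow{f}Z\xrightarrow{g}Y$ be morphisms of projective schemes, where $W$ is a disjoint union of irreducible varieties of dimension $\ge w$. Let $\eta$ be $f$-ample. Then there is a morphism $\rho:Rf_*I_W\to Rf_*I_W\langle-1\rangle$ such that*
$$\rho(\eta\, b)=b$$
*for every $y\in Y$ and every $b\in H^*(W_y,I_W)$ of perversity less than $w-\dim Z_y$.*

**Proof.** Write $A=Rf_*I_W=A'\oplus A''$, where $A'$ collects the perverse cohomology in degrees $<w$. By (b), the map $\eta:A'\langle-1\rangle\to A$ is injective on all perverse cohomology objects. These are semisimple, so we may choose left inverses on them. Their direct sum is a morphism $\rho_0:A\to A'\langle -1\rangle$. The composition $\rho_0\eta$ induces the identity on perverse cohomology, so it is an automorphism. Put $\rho=(\rho_0\eta)^{-1}\rho_0$.

Near $y$ the fibres of $g$ have dimension at most $\dim Z_y$. By (c), the class $b$ has no component in $A''$, and the formula follows. ∎

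Being a morphism of complexes on $Z$, the operator $\rho$ is linear over $H^*(Z_y)$. It lowers degrees by two, so it kills $H^0(W_y,I_W)$.

## 2. Fano fibrations, first properties.

**Definition 2.0.** A *Fano fibration* is a surjective morphism $\varphi:X\to Y$ with connected fibres, from a smooth projective variety onto a normal projective variety, such that $0<\dim Y<\dim X$ and $-K_X$ is $\varphi$-ample. Its *length* $\ell$ is the minimum of $-K_X\cdot C$ over rational curves $C$ contracted by $\varphi$.

We put $n=\dim X$, $m=\dim Y$ and $d=n-m$. Relative Kodaira vanishing gives $R\varphi_*\mathcal O_X=\mathcal O_Y$. Mori's theorem applied to a general fibre gives $d\ge\ell-1$. We fix an arbitrary ample line bundle $L$ on $X$.

*(2.1).* In the rest of this section we assume $2\ell>n$. A contracted rational curve $C$ with $-K_X\cdot C\le n$ will be called a *line*. It need not be smooth.

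Let $M$ be the union of the components of $\mathrm{RatCurves}^n(X)$ which parametrize lines [K, II.2]. Since $n<2\ell$, a line cannot degenerate to a reducible or multiple cycle. Hence $M$ is a finite disjoint union of normal projective varieties, each of dimension at least $n+\ell-3$. Let $\pi:U\to M$ be the universal $\mathbf P^1$-bundle and $u:U\to X$ the evaluation map. Both $U$ and $M$ are schemes over $Y$.

Put $\Gamma=U\times_MU$. We view $\Gamma$ as a $\mathbf P^1$-bundle over $U$ by the first projection, with the diagonal $\Delta$ as a section. Let $x_0,x_1:\Gamma\to X$ be the two evaluations. Pull-backs by $x_i$ are marked with the index $i$. Let $a$ be the degree of $L$ on lines, a locally constant function on $M$. Then there is a line bundle $\psi$ on $U$ such that, on $\Gamma$,
$$L_1-L_0=a\Delta+\psi.\tag{2.1.1}$$

**Lemma 2.2.** *Any two points of a fibre of $\varphi$ are joined by a chain of lines.*

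**Proof.** The fibres are rationally chain connected by [HM, Theorem 1.2]. Let $f:\mathbf P^1\to X_y$ be the normalization of a rational curve $C$ with $-K_X\cdot C>n$, and assume $f(0)\ne f(\infty)$. The deformations of $f$ in $X$ which fix $f(0)$ have dimension at least $n+1$ at $[f]$. They stay in $X_y$, whose dimension is at most $n-1$. So those which also fix $f(\infty)$ have dimension at least $2$. By bend and break [K, II.5], the curve $C$ degenerates to a connected non-integral rational cycle through both points. We conclude by induction on the anticanonical degree. ∎

**Lemma 2.3.** *Every curve in $\Gamma$ contracted by $(x_0,x_1)$ lies in $\Delta$. The line bundle $\psi$ is $u$-ample, and $\dim U_y\le2\dim X_y-1$ for all $y$.*

**Proof.** Let $B$ be the normalization of a contracted curve. The map $B\to M$ is not constant, because $u$ is finite on the fibres of $\pi$. Hence the ruled surface $B\times_MU$ is mapped onto a surface in $X$. The two projections $\Gamma\to U$ give two sections of this ruled surface. Both are contracted, so both have negative self-intersection. A ruled surface has at most one such curve (compare the Sublemma in [BW, §6]), so the sections coincide. This proves the first assertion, and the bound on $\dim U_y$ follows from it.

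Let $V$ be an irreducible subvariety of dimension $s$ in a fibre of $u$, and let $\Gamma_V$ be the $\mathbf P^1$-bundle over it. On $\Gamma_V$ we have $L_0=0$ and $L_1\cdot\Delta=0$. So (2.1.1) gives $L_1^{s+1}\cdot\Gamma_V=a\,\psi^s\cdot V$. This number is positive, since $x_1$ is generically finite on $\Gamma_V$. Now apply the Nakai–Moishezon criterion. ∎

*(2.4).* The classes $1$ and $u^*L$ give an isomorphism $R\pi_*\mathbf Q_U\cong\mathbf Q_M\oplus\mathbf Q_M\langle-1\rangle$. Thus for $\alpha\in H^i(X_y)$ we can write uniquely
$$u^*\alpha=\gamma+u^*L\cdot\beta,$$
where $\gamma$ and $\beta$ are pulled back from $M_y$. We call $\beta\in H^{i-2}(U_y)$ the *slope* of $\alpha$. The map $\alpha\mapsto\beta$ is induced by a morphism $R\varphi_*\mathbf Q_X\to R(\varphi u)_*\mathbf Q_U\langle-1\rangle$. On $\Gamma_y$ we have
$$\alpha_1-\alpha_0=(L_1-L_0)\,\beta.\tag{2.4.1}$$

**Lemma 2.5.** *If $i>0$ and the slope of $\alpha$ vanishes in $\bar H^{i-2}(U_y)$, then $\alpha$ vanishes in $\bar H^i(X_y)$.*

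**Proof.** Fix $x\in X_y$. The chains of $s$ lines starting at $x$ form a projective scheme
$$C_s=\{x\}\times_X\Gamma\times_X\dots\times_X\Gamma.$$
By (2.4.1), the pull-backs of $\alpha$ by two consecutive points of the chain agree in $\bar H^i(C_s)$. The first pull-back is zero, hence so is the last. By 2.2 the end points of the schemes $C_s$ cover $X_y$. Finitely many of these schemes suffice, because the ground field is uncountable. Now apply 1.1. ∎

## 3. Examples.

The following fibrations show what can happen when $2\ell\le n$.

**Example 3.1.** (cf. [BW, 3.1]) Let $Y$ be smooth of dimension $m\ge\ell+1\ge3$, and let $s_0,\dots,s_\ell$ be general sections of a very ample line bundle. The divisor $X=\{\sum s_iz_i=0\}\subset Y\times\mathbf P^\ell$ is smooth, and it is the projectivization of a Bănică sheaf of rank $\ell$. The map $X\to Y$ has length $\ell$, and $n=m+\ell-1$. The fibres jump over the common zeros of the $s_i$, a set of dimension $m-\ell-1=n-2\ell$.

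**Example 3.2.** ([BW, 3.2]) Let $\mathcal Q$ be the universal rank two quotient bundle on the Grassmannian $G(2,\ell+1)$. Then $\mathbf P(\mathcal Q\oplus\mathcal O)\to\mathbf P^{\ell+1}$ is a Fano fibration of length $\ell$ with $n=2\ell$. Its general fibre is $\mathbf P^{\ell-1}$, and one fibre is the Grassmannian itself. So already for $n=2\ell$ the jump can be arbitrarily large.

**Example 3.3.** Jumps at $n=2\ell$ are not confined to scrolls. Take coordinates $t$ on $\mathbf C^3$ and $(v,v',w)\in\mathbf C^3\times\mathbf C^3\times\mathbf C$ on $\mathbf P^6$. Define $X\subset \mathbf C^3\times\mathbf P^6$ by
$$t\cdot v=t\cdot v'=0,\qquad v\times v'=w^2t.$$
Over each standard chart of $\mathbf P^6$ the equations can be solved, and $X$ is $\mathbf C^6$ there. The fibre over $t\neq0$ is a smooth quadric threefold. The fibre over $0$ is the four-dimensional cone over $\mathbf P^1\times\mathbf P^2$. Twisting $v$ by $\mathcal O_{\mathbf P^3}(1)$ extends this to a Fano fibration over $\mathbf P^3$ with $n=6$ and $\ell=3$.

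## 4. Pairs of lines.

*(4.0).* In this section $\varphi$ is a Fano fibration with $2\ell>n$. We fix $y\in Y$ and put
$$D=\dim X_y,\qquad c=n+2\ell-1-2D.$$
Let $T$ be the disjoint union of the normalizations of the components of $U\times_XU$, with projections $p_1,p_2:T\to U$ and $u_T:T\to X$. Since $X$ is smooth, every component of $T$ has dimension at least
$$2(n+\ell-2)-n=n+2\ell-4.$$
For a class $b$ on $U$ or on a subscheme of $U$, we write $b_i=p_i^*b$. We use the same symbol for its image in cohomology with coefficients in $I_T$.

**Lemma 4.1.** *Let $\alpha\in H^i(X_y)$ have perversity $\le c$, and let $\beta$ be its slope. Then there is a class $\varepsilon\in H^{i-4}(T_y,I_T)$ of perversity $\le c-4$ such that*
$$\beta_2-\beta_1=(\psi_2-\psi_1)\,\varepsilon .$$

**Proof.** Let $\widetilde W=T\times_{U\times U}(\Gamma\times\Gamma)$. This is a $\mathbf P^1\times\mathbf P^1$-bundle over $T$, so its components have dimension at least $w:=n+2\ell-2$. A point of $\widetilde W$ consists of two lines through a point $x_0$, a point $x_1$ on the first line and a point $x_2$ on the second.

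Let $W^\circ\subset\widetilde W$ be the complement of the two pull-backs of $\Delta$. It is a bundle of affine planes over $T$. Consider the Stein factorization
$$(x_0,x_1,x_2):\ \widetilde W\xrightarrow{\ \mu\ }W\longrightarrow X\times X\times X .$$
By 2.3, no curve contracted by this map meets $W^\circ$. Hence $\mu$ is birational on every component, and it is an isomorphism over the open set $\mu(W^\circ)$. By 1.0(b), $I_W$ is a direct summand of $R\mu_*I_{\widetilde W}$. We obtain a morphism
$$j:R\mu_*\mathbf Q_{\widetilde W}\to I_W$$
which over $W^\circ$ is the natural map. On the cohomology of the fibres over $y$ it is $H^*(W_y)$-linear.

On $\widetilde W_y$, formula (2.4.1) gives $\alpha_1-\alpha_0=(L_1-L_0)\beta_1$ and $\alpha_2-\alpha_0=(L_2-L_0)\beta_2$. We subtract these and apply $j$:
$$(L_0-L_1)\,j(\beta_2-\beta_1)=(L_2-L_1)\,j(\beta_2)-(\alpha_2-\alpha_1)\,j(1).\tag{4.1.1}$$

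Now forget the middle point. The line bundle $L_0-L_1$ is ample relative to
$$(x_1,x_2):W\to X\times_YX,$$
because $W$ is finite over $X\times X\times X$. Let $\rho$ be the operator given by 1.4 for this map and this line bundle. The class $j(\beta_2-\beta_1)$ has perversity at most $c-2<w-2D$, so $\rho$ takes the left side of (4.1.1) to $j(\beta_2-\beta_1)$. On the right side, the classes $L_2-L_1$ and $\alpha_2-\alpha_1$ come from $X_y\times X_y$, and $\rho(j(1))=0$. Therefore
$$j(\beta_2-\beta_1)=(L_2-L_1)\,\rho(j(\beta_2)).$$

The derived direct image of $I_{W^\circ}$ on $T$ is $I_T$. So restriction to $W^\circ$ gives a morphism from the direct image of $I_W$ on $Y$ to that of $I_T$. It takes $j(\beta_i)$ to $\beta_i$, and by (2.1.1) it turns multiplication by $L_2-L_1$ into multiplication by $\psi_2-\psi_1$. Let $\varepsilon$ be the image of $\rho(j(\beta_2))$. It is obtained from $\alpha$ by a morphism $R\varphi_*\mathbf Q_X\to R(\varphi u_T)_*I_T\langle-2\rangle$, which gives the bound on its perversity. ∎

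*(4.2).* We restate the lemma as the vanishing of an operator defined over $X$. By 2.3 the line bundle $\eta=\psi_2-\psi_1$ is $p_1$-ample. Let $\rho'$ be the operator given by 1.4 for $T\xrightarrow{p_1}U\to Y$ and $\eta$. Put
$$\Theta=(1-\eta\rho')\circ(p_2^*-p_1^*):\ Ru_*\mathbf Q_U\longrightarrow Ru_{T*}I_T .$$
Since $\dim U_y\le 2D-1$, we have $c-4<n+2\ell-4-\dim U_y$. So in the situation of 4.1 we get $\rho'(\eta\varepsilon)=\varepsilon$, and hence
$$\Theta(\beta)=0.\tag{4.2.1}$$

By 2.2, some component $U'$ of $U$ dominates $X$. Put $r=\dim U'-n$, so that $r\ge\ell-2$. As $X$ is smooth, the fundamental class of $U'$ defines integration along the fibres,
$$t:Ru_*\mathbf Q_U\to\mathbf Q_X\langle-r\rangle.$$
By 2.3 the constant $t(\psi^r)\in H^0(X)$ is positive, and we rescale $t$ to make it $1$. For $0\le k\le r$ put
$$t_k=t\circ\psi^{r-k}:\ Ru_*\mathbf Q_U\to\mathbf Q_X\langle-k\rangle .$$

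**Lemma 4.3.** *For $s\le2r+1$ the morphism $(\Theta,t_0,\dots,t_r)$ induces an injection*
$$\bar H^s(U_y)\longrightarrow\bar H^s(T_y,I_T)\oplus\bigoplus_{k=0}^r\bar H^{s-2k}(X_y).$$

**Proof.** The source and the target of this morphism have weights $\le0$. By 1.1, applied on $X_y$, it suffices to prove the same statement for the stalks at a point $x\in X_y$. So let $b\in\bar H^s(U_x)$, with $s\le 2r+1$, be killed by $\Theta$ and by all the $t_k$.

Since $\Theta(b)=0$, the class $b_2-b_1$ is divisible by $\psi_2-\psi_1$ in $\bar H^*(T_x,I_T)$. Choose a surjection $V\to U_x$ with $V$ smooth and projective, possibly disconnected, and put $H=H^*(V)$. By 1.1 we have $\bar H^*(U_x)\subset H$. The map $T_x\to U_x\times U_x$ is finite and surjective. Hence 1.2 applies to the direct image of $I_T|_{T_x}$ on $U_x\times U_x$ and to the map from $V\times V$. It shows that $b_2-b_1$ is divisible by $\psi_2-\psi_1$ in $H\otimes H$. In other words,
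$$b\otimes1=1\otimes b\quad\text{in }H\otimes_{\mathbf Q[\psi]}H.\tag{4.3.1}$$

The stalk of $t$ is a linear form on $\bar H^{2r}(U_x)$ with value $1$ on $\psi^r$. Extend it to a linear form $t_x$ on $H$ which vanishes outside degree $2r$, and define
$$\sigma:H\to\mathbf Q[\psi]/(\psi^{r+1}),\qquad \sigma(h)=\sum_{k=0}^r t_x(h\psi^{r-k})\,\psi^k .$$
This map is $\mathbf Q[\psi]$-linear, because $t_x(h\psi^{r+1})=0$. It satisfies $\sigma(1)=1$ and $\sigma(b)=0$. Applying $1\otimes\sigma$ to (4.3.1) gives $b\in\psi^{r+1}H$. Since $s<2r+2$, we get $b=0$. ∎

**Proposition 4.4.** *Let $i<2\ell$. Every vertical class $\alpha\in H^i(X_y)$ of perversity $\le c$ vanishes in $\bar H^i(X_y)$.*

**Proof.** We use induction on $i$. For $i=0$ a vertical class is zero, since $\varphi_*\mathbf Q_X=\mathbf Q_Y$.

Let $i>0$ and let $\beta$ be the slope of $\alpha$. The class $t_k(\beta)$ is the image of $\alpha$ under a morphism $R\varphi_*\mathbf Q_X\to R\varphi_*\mathbf Q_X\langle-k-1\rangle$. So it is vertical, of perversity $\le c$, and of degree less than $i$. By induction it vanishes in $\bar H^*(X_y)$. Moreover $\Theta(\beta)=0$ by (4.2.1). Since $i-2\le2\ell-3\le 2r+1$, Lemma 4.3 shows that $\beta$ vanishes in $\bar H^{i-2}(U_y)$. We conclude by 2.5. ∎

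**Corollary 4.5.** *All fibres of $\varphi$ are irreducible of dimension $d$.*

**Proof.** We claim that if $D\ge\ell$, then $H^{2D}(X_y)$ contains no non-zero vertical class.

Suppose that it does. Write $R\varphi_*\mathbf Q_X=\bigoplus Q^{n+k}[-n-k]$ as in 1.0(b). Then for some $k$ the summand $\mathcal H^{2D-n-k}(Q^{n+k})_y$ of $H^{2D}(X_y)$ contains a non-zero vertical class. Perverse sheaves have no stalks in positive degrees, so $k\ge2D-n$. This summand is pure of weight $2D$, because $H^{2D}(X_y)$ is.

Hard Lefschetz gives an isomorphism $Q^{n+k}(k)\cong Q^{n-k}$. It carries our class to a vertical class
$$\alpha\in\mathcal H^{2D-n-k}(Q^{n-k})_y\subset H^{2D-2k}(X_y).$$
This summand is pure of weight $2D-2k$, so $\alpha$ does not vanish in $\bar H^{2D-2k}(X_y)$. The perversity of $\alpha$ is at most
$$n-k\le2n-2D\le c,$$
where the last inequality is the assumption $2\ell>n$. The degree of $\alpha$ is at most $2n-2D$, which is less than $2\ell$ because $D\ge\ell$. This contradicts 4.4 and proves the claim.

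If $D>d$, then $D\ge\ell$, and all of the non-zero group $H^{2D}(X_y)$ is vertical. This is excluded by the claim, so $\varphi$ is equidimensional.

Suppose $d\ge\ell$. Over the open set where $\varphi$ is smooth, the sheaf $R^{2d}\varphi_*\mathbf Q$ is constant of rank one. This open set is locally connected at $y$, because $Y$ is normal. By the claim, $H^{2d}(X_y)$ therefore has dimension one, so $X_y$ is irreducible.

If $d=\ell-1$, the general fibre is $\mathbf P^d$ by [CMS]. An equidimensional fibration of length $d+1$ with general fibre $\mathbf P^d$ has irreducible fibres by [HN, 3.1]. ∎

## 5. Equidimensional maps, smoothness of the base.

The base of an equidimensional Fano fibration is known to be smooth if it has quotient singularities. This is due to Fujita, see [AW2, 1.4]. We need the statement without that assumption. The proof uses Hilbert–Kunz multiplicities [M] and the action of Frobenius on Chern characters, as in [R].

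**Proposition 5.1.** *Let $\varphi:X\to Y$ be an equidimensional morphism of a smooth projective variety onto a normal projective variety, such that $R\varphi_*\mathcal O_X=\mathcal O_Y$. Then $Y$ is smooth and $\varphi$ is flat.*

**Proof.** An equidimensional map of smooth varieties is flat, so it suffices to show that $Y$ is smooth. Suppose that $y$ is a singular point. Intersecting $d$ general very ample divisors, we find a subvariety $X'\subset X$ which is finite and surjective over a neighbourhood of $y$. Since $Y$ is normal, the trace splits $\mathcal O_Y\to\varphi_*\mathcal O_{X'}$ near $y$.

We spread out these data and reduce at a general closed point. So we may assume that the hypotheses, the singular rational point $y$ and the splitting are all given over a finite field $k$.

Let $(R,\mathfrak m)$ be the local ring of $y$. Below, $N$ denotes an $R$-module of finite length, $q$ a power of $\#k$, and $N^{(q)}$ the pull-back of $N$ by the $q$-th power Frobenius. Dimensions of modules of finite length are taken over $k$.

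*Step 1: the sheaves $\varphi^*N$ are Cohen–Macaulay.* Let $x\in X_y$ be a closed point and put $A=\widehat{\mathcal O}_{X,x}$. Let $z=(z_1,\dots,z_d)$ be a lift to $A$ of a system of parameters of $A/\mathfrak mA$. Then $A$ is a finite extension of the domain $B=\widehat R[[z]]$, say of rank $\delta$.

For a $B$-module $P$ of finite length we have
$$q^n\dim(P\otimes_BA)=\dim(P^{(q)}\otimes_BA)=\delta\dim P^{(q)}+O(q^{n-1}).$$
The first equality holds because $A$ is regular. The second holds because there are injections $B^\delta\to A\to B^\delta$ with torsion cokernels.

Apply this to $P=N\otimes_RB/(z_1^s,\dots,z_d^s)$, for which $\dim P^{(q)}=(sq)^d\dim N^{(q)}$. We find that the limit
$$\lambda(N)=\lim_{q\to\infty} q^{-m}\dim N^{(q)}$$
exists, and that for all $s\ge1$
$$\dim\bigl(N\otimes_RA/(z_1^s,\dots,z_d^s)\bigr)=s^d\,\delta\,\lambda(N).\tag{5.1.1}$$
By Lech's formula, the multiplicity of $z$ on $N\otimes A$ equals its colength. Hence $z$ is a regular sequence on $N\otimes A$.

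This multiplicity is proportional to $\lambda(N)$. Taking $x$ on a single component of $X_y$, we see that the $d$-dimensional cycle of $\varphi^*N$ equals $\lambda(N)Z$, where $Z$ is a cycle with rational coefficients independent of $N$.

*Step 2: there is a constant $C$ with $|\chi(X,\varphi^*N)|\le C\dim N$ for all $N$.* Let $v\in N$ be a non-zero element killed by $\mathfrak m$, and let $\mathcal G_v\subset\varphi^*N$ be the subsheaf generated by $v$. We have an exact sequence
$$0\to\mathcal G_v\to\varphi^*N\to\varphi^*(N/Rv)\to0 .$$
By Step 1, at every closed point of $X_y$ the sequence $z$ is regular on all three terms, and the sequence stays exact modulo $z$. Thus $\mathcal G_v\otimes A/(z)$ is the submodule of $N\otimes A/(z)$ generated by $v$. Its dimension is $\delta\lambda_v$, where
$$\lambda_v=\lambda(N)-\lambda(N/Rv).$$
The splitting shows that $v$ remains non-zero on $X'$. So $\mathcal G_v\neq0$, and therefore $\lambda_v>0$.

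Fix one pair $(x,z)$ and put $S=A/(z)$. We claim that the annihilator of $v\otimes 1\in N\otimes S$ determines $\mathcal G_v$ up to isomorphism. Indeed, suppose that $v\in N$ and $v'\in N'$ give the same annihilator. Then $v''=(v,v')\in N\oplus N'$ gives it too, so $\lambda_v=\lambda_{v''}=\lambda_{v'}$. Hence at every closed point the surjection $\mathcal G_{v''}\to\mathcal G_v$ is bijective modulo the parameters chosen there. These are regular on the target, so the kernel vanishes by Nakayama's lemma. The same applies to $\mathcal G_{v''}\to\mathcal G_{v'}$, and the claim follows.

The annihilators contain $\mathfrak mS$, and $S/\mathfrak mS$ is a finite ring. So there are only finitely many sheaves $\mathcal G_v$. The bound follows by induction on $\dim N$.

*Step 3: the numbers $\lambda(N)$ are integers.* The Frobenius map of $X$ is flat and multiplies $\mathrm{ch}_j$ by $q^j$. By Riemann–Roch,
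$$\chi(X,\varphi^*N^{(q)})=\sum_{j\ge m}q^j\int_X\mathrm{ch}_j(\varphi^*N)\,\mathrm{td}(X).$$
By Steps 1 and 2 the left side is $O(q^m)$. So all the integrals with $j>m$ vanish. Since $\mathrm{ch}_m(\varphi^*N)=\lambda(N)Z$, we get
$$\chi(X,\varphi^*N)=\theta\,\lambda(N)$$
with a constant $\theta$ independent of $N$.

To find $\theta$, let $J\subset R$ be generated by a system of parameters, and let $e(J)$ be its multiplicity. By equidimensionality, the parameters form a regular sequence on $X$ along $X_y$. The Koszul complex and the equality $R\varphi_*\mathcal O_X=\mathcal O_Y$ give $\chi(X,\varphi^*(R/J))=e(J)$. Lech's formula gives $\lambda(R/J)=e(J)$. Thus $\theta=1$.

*Step 4.* By Steps 2 and 3, every $\lambda_v$ is at least $1$. A composition series of $R/J$ now gives
$$\lambda(k)+\dim(R/J)-1\le\lambda(R/J)=e(J)\le\dim (R/J).$$
So $\lambda(k)\le1$. By (5.1.1), the $B$-module $A$ of rank $\delta$ is generated by $\delta$ elements, hence it is free. Since $A$ is regular, so are $B$ and $R$. This contradicts the choice of $y$. ∎

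## 6. Fibrations of large length, adjunction.

Corollary 4.5 and Proposition 5.1 together give the main result.

**Theorem 6.1.** *Let $\varphi:X\to Y$ be a Fano fibration of a smooth projective $n$-fold, of length $\ell>n/2$. Then $Y$ is smooth, $\varphi$ is flat, and all fibres of $\varphi$ are irreducible.*

For smaller lengths we obtain the following.

**Theorem 6.2.** *Let $\varphi:X\to Y$ be a Fano fibration of a smooth projective $n$-fold, of length $\ell$. Let $\Sigma\subset Y$ be the set of points at which $Y$ is singular, or over which the fibre is reducible or has dimension greater than $n-\dim Y$. Then*
$$\dim\Sigma\le n-2\ell,$$
*where a negative bound means that $\Sigma$ is empty. The map $\varphi$ is flat over the complement of $\Sigma$. For all $n\ge2\ell\ge4$ there are fibrations for which equality holds.*

**Proof.** The set $\Sigma$ is constructible and nowhere dense. Put $h=n-2\ell+1$. If $h\le0$ we apply 6.1, and if $h\ge m$ the bound is clear.

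Otherwise let $Y'$ be the intersection of $h$ general very ample divisors on $Y$. By Bertini's theorem and adjunction, $\varphi^{-1}(Y')\to Y'$ is a Fano fibration of length at least $\ell$, and its total space has dimension $2\ell-1$. By 6.1 its fibres are irreducible of dimension $d$, and $Y'$ is smooth. Hence $Y$ is smooth along $Y'$. So $\Sigma$ does not meet $Y'$, which gives $\dim\Sigma<h$.

Over a point outside $\Sigma$, the map $\varphi$ is an equidimensional map of smooth varieties, so it is flat. Equality in the bound holds in Example 3.1. ∎

*(6.3).* Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$. Let $\varphi:X\to Y$ be a morphism with connected fibres onto a normal variety of dimension $m$, with $0<m<n$. We say that $(X,L)$ is a *fibration of coindex $k$* if $\tau=n-m+1-k$ is positive and $K_X+\tau L$ is the pull-back of an ample line bundle from $Y$. For $k=0,1,2,3$ these are the scrolls and the quadric, del Pezzo and Mukai fibrations of adjunction theory [BS2].

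**Corollary 6.4.** *A fibration of coindex $k$ with $n\ge2m+2k-1$ is flat with irreducible fibres over a smooth base. In particular, a scroll with $n\ge2m-1$ is a projective bundle. The same is true of an elementary contraction of fibre type of length $n-m+1$ with $n\ge 2m-1$.*

**Proof.** The length is at least $\tau$, and the assumption says that $2\tau>n$. So 6.1 applies. It also applies to the contraction in the last sentence. An equidimensional scroll is a projective bundle by [F, 2.12], and so is an equidimensional elementary contraction of length $n-m+1$ by [HN, 1.3]. ∎

Examples 3.1 and 3.3 show that the bound in 6.4 cannot be lowered by one for scrolls or for quadric fibrations.

Finally, when $X$ is covered by curves of degree one, the existence of the fibration need not be assumed.

**Corollary 6.5.** *Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$ of Picard number greater than one. Assume that $X$ is covered by an irreducible family of rational curves $C$ with $L\cdot C=1$ and $-K_X\cdot C>n/2$. Then these curves are contracted by an elementary contraction of $X$ onto a smooth variety, and this contraction is flat with irreducible fibres.*

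**Proof.** By the theorem of Novelli and Occhetta [NO], which extends [BSW], the class of $C$ spans an extremal ray. Its contraction is a Fano fibration. Since $L\cdot C=1$, its length equals $-K_X\cdot C$. Now apply 6.1. ∎
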